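# The attractors of a critical Boolean network chosen at random

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Kauffman's model, each of $n$ nodes reads two random nodes and is updated by a random Boolean function. Kauffman suggested in 1969 that a typical network has about $\sqrt n$ attractors, of length about $\sqrt n$. We prove that the number of attractors is $\exp(\Theta(n^{1/3}))$ in probability. With high probability, the attractor reached from a given state has length at least $\exp(c\log^2 n)$, and no bound of larger order in the exponent holds with high probability. We also find the joint limit law of the numbers of non-frozen and relevant nodes.

**Keywords:** random Boolean networks; Kauffman model; random digraphs; one-in-core

## 1 Introduction

### 1.1 The model and the history

A Boolean network on $[n]=\{1,\dots,n\}$ gives each node $v$ a *gate*. A gate consists of $K\ge2$ slots, a node (the *input*) in each slot, and a function $f_v:\{0,1\}^K\to\{0,1\}$. A state is a vector in $\{0,1\}^n$. All nodes are updated at once: $x_v(t+1)$ is $f_v$ applied to the values at time $t$ of the inputs of $v$. Every trajectory ends in a periodic orbit, called an *attractor*. Let $A_n$ be the number of attractors, $L_n(x)$ the length of the one reached from $x$, and $L_n^*=\max_xL_n(x)$.

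We choose the $Kn$ inputs independently and uniformly from $[n]$, and the functions independently from a fixed law. The wiring is thus the random $K$-out digraph that underlies a random deterministic automaton.

Kauffman [13] proposed the case $K=2$, with all sixteen functions equally likely, as a model of gene regulation. His simulations suggested that the median number and length of the attractors both grow like $\sqrt n$. Derrida and Pomeau [5] later placed this model at the critical point between order and chaos.

Łuczak and Cohen [15] proved that most nodes stop changing. Lynch [16] proved that the length of the attractor reached from a random state is unbounded in probability, and that its mean is superpolynomial. Samuelsson and Troein [19] showed that $\mathbb EA_n$ is superpolynomial. For one input per node, see Drossel, Mihaljev and Greil [7], and Fink and Sheldon [9], who found an exponential mean. Since means can be dominated by rare networks, these results do not decide Kauffman's claim about medians.

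The typical network has been studied numerically and by continuum approximations. Following work on frozen and relevant nodes [10, 1, 2], Socolar and Kauffman [22] and Kaufman, Mihaljev and Drossel [14] predicted that about $n^{2/3}$ nodes do not freeze. They also predicted that about $n^{1/3}$ nodes determine the attractors, and [14] found that these mostly form simple loops. See also [17, 18] and the survey [6]. This picture points to a stretched exponential number of attractors. To our knowledge, it has not been proved.

We treat a class of laws. Assume that the law of $f_v$ is invariant under permuting the variables and under negating any one of them. Let $c_j$ be the probability that $f_v$ is non-constant on a given $j$-dimensional face of the cube, and put
$$g(u)=\sum_{j=0}^K\binom Kj u^j(1-u)^{K-j}c_j .$$
Call the law *critical* if, for some $\kappa>0$,
$$g(u)=u-\kappa u^2+O(u^3)\quad\text{and}\quad g(u)<u\ \text{ for }0<u\le1. \tag{1}$$
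Kauffman's model is critical, with $g(u)=u-u^2/8$. The appendix gives further examples. Throughout, the law is fixed and critical, logarithms are natural, and *whp* means with probability tending to one.

### 1.2 Our results and a sketch of proof

We show that both parts of the $\sqrt n$ law are false for the typical network, and we find the order of $\log A_n$. The proof divides the network into three layers.

A *partial state* is a vector $y\in\{0,1,*\}^n$. To *restrict* a gate by $y$, substitute $y_w$ in each slot whose input $w$ has $y_w\ne*$, and regard the other slots as distinct variables. A slot is *live* for $y$ if the restriction depends on it. Let $y(0)=(*,\dots,*)$. Let $y_v(t+1)$ be the value of the restriction of gate $v$ by $y(t)$ if that restriction is constant, and $*$ otherwise. Stars only disappear, so $y(t)$ reaches a limit $y(\infty)$. The nodes starred in $y(\infty)$ form the *free set* $S$. The others are *frozen*.

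Define a digraph $\Gamma$ on $S$ by drawing an arc from $v$ to the input of each slot of $v$ that is live for $y(\infty)$. Its *one-in-core* $\mathcal O$ is the set of nodes reachable from a cycle. These are the relevant nodes. The three layers are $\mathcal O$, $S\setminus\mathcal O$ and the frozen nodes.

Our main tool comes from Cai and Devroye [3]. They observed that a set is the one-in-core exactly when it is closed, it has minimum in-degree at least one, and its complement is acyclic. The last condition involves different arcs from the first two, so the probability factors. We use a factorization of this kind twice. The first use shows that, given the freezing process, $\Gamma$ is a random mapping with about $\sqrt{|S|}$ additional arcs. The second gives a local limit theorem for $|\mathcal O|$. In [3] the probability of acyclicity tends to a constant, whereas here it tends to zero and its asymptotics involve a Brownian area.

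Let $b$ be $\binom K2$ times the probability that $f_v$, on a given two-dimensional face, depends on both variables. In Kauffman's model $b=5/8$. Let $B$ be a standard Brownian motion, and let $R_x$ be a three-dimensional Bessel bridge from $x$ to $0$ on $[0,1]$. Put
$$\xi=\sup\{x\ge0:B(x)\ge\kappa x^2\},$$
$$\rho_\beta(x)=x\,e^{-x^2/2-\beta^2/6}\ \mathbb E\Big[e^{-2\beta\int_0^1R_x(z)\,dz}\Big]\sum_{j\ge0}\frac{(\beta x^3/2)^j}{(j!)^2},\qquad x>0 .$$

**Theorem 1 (Limit law).** *For every $\beta\ge0$ arising below, $\rho_\beta$ is a probability density, and*
$$\Big(\frac{|S|}{n^{2/3}},\frac{|\mathcal O|}{n^{1/3}}\Big)\xrightarrow{d}\big(\xi,\eta\sqrt\xi\big),$$
*where, given $\xi$, the variable $\eta$ has density $\rho_\beta$ with $\beta=b\,\xi^{3/2}$. Both coordinates of the limit lie in $(0,\infty)$ almost surely.*

**Remark.** The function $\rho_0$ is the Rayleigh density, which governs the number of cyclic points of a random mapping. The $j$-th term of the series corresponds to a core with $j$ more arcs than nodes.

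The one-in-core bounds the number of periodic states. In the other direction, a cycle of $\Gamma$ whose nodes all have out-degree one runs as a shift register, unaffected by the other free nodes. One long register produces many attractors, and many short ones produce a long period.

**Theorem 2 (The number of attractors).**

(a) *For every $\delta>0$ there is $\varepsilon>0$ such that, for large $n$,*
$$\mathbb P\big(e^{\varepsilon n^{1/3}}\le A_n\le e^{n^{1/3}/\varepsilon}\big)\ge1-\delta .$$
*In particular, the median of $A_n$ is $\exp(\Theta(n^{1/3}))$.*

(b) $\mathbb EA_n=\exp(\Theta(n))$.

**Theorem 3 (The length of attractors).** *There are constants $c,p_0>0$ such that, for every $\varepsilon>0$:*

(a) $\max_x\mathbb P\big(L_n(x)<e^{c\log^2n}\big)\to0$;

(b) *whp $\log L_n^*\ge(\frac1{18}-\varepsilon)\log^2n$, and $n^{-1/3}\log L_n^*$ is bounded in probability;*

(c) $\liminf_n\mathbb P\big(\log L_n^*\le(\frac1{18}+\varepsilon)\log^2n\big)\ge p_0$.

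Part (a) applies in particular to a uniformly random initial state. It needs an additional argument, because the registers can be overwritten before the rest of the network freezes. By (c), neither the order $\log^2n$ in (a) nor the constant $1/18$ in (b) can be improved. We do not determine the order of the median length.

Sections 2 and 3 prove Theorem 1. Sections 4 and 5 prove Theorems 2 and 3, and Section 6 discusses extensions.

## 2 The size of the free set

### 2.1 De-randomizing the frozen nodes

Say that $y'$ *refines* $y$ if it arises from $y$ by replacing some stars with values. In that case a slot that is live for $y'$ is live for $y$. Also, a gate that is constant for $y$ is constant for $y'$, with the same value. By induction, $y(t+1)$ refines $y(t)$, and every trajectory satisfies
$$x(t')\text{ refines }y(t)\quad\text{for all }t'\ge t. \tag{2}$$

If a fixed partial state has a proportion $u$ of stars, a random gate is non-constant for it with probability $g(u)$. Hence $g$ is nondecreasing, and (1) gives $\kappa_0>0$ with
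$$\kappa_0u\le g(u)\le u-\kappa_0u^2,\qquad 0\le u\le1. \tag{3}$$

For a fixed set $W\subseteq[n]$, define $y^W(t)$ like $y(t)$, except that the nodes of $W$ stay starred forever. This process does not depend on the gates of $W$, and $y(t)$ refines $y^W(t)$. Let $u_t^W$ be its proportion of stars, and write $u_t=u_t^\emptyset$. Let $\mathcal H=(y(t))_{t\ge0}$ and $s=|S|$.

Part (a) of the next lemma is a device familiar from epidemics and bootstrap percolation [20, 12].

**Lemma 1.** (a) *Let $V_1,\dots,V_n$ be independent and uniform on $[0,1]$. The sequence $(nu_t^W)_{t\ge 0}$ has the law of*
$$N_0=n,\qquad N_{t+1}=|W|+\#\{v\notin W:V_v\le g(N_t/n)\}.$$

(b) *Given $\mathcal H$, the gates of $S$ are independent, and each is a random gate conditioned to be non-constant for $y(\infty)$.*

*Proof.* Prescribe the partial states up to some time $t\le\infty$. The process follows them exactly when each gate outside $W$, restricted by each prescribed state, returns the next prescribed entry of its node. This is an intersection of events concerning different gates, so the gates remain independent.

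For a node still starred at time $t\ge1$, the condition is that its gate is non-constant for the state at time $t-1$, since this implies the earlier conditions. Taking $t=\infty$ gives (b).

For finite $t$, each starred node outside $W$ keeps its star independently, with probability $g(u_t^W)/g(u_{t-1}^W)$. At the first step the probability is $g(1)$. The sequence $N_t$ has the same transitions. ∎

**Lemma 2.** *There is a constant $C_0$ such that, for $|W|\le n^{3/5}$, with probability at least $1-2\exp(-2n^{1/5})$,*
$$u_t^W\le C_0/t\quad\text{for all }1\le t\le n^{1/5}.$$

*Proof.* By Lemma 1(a) and the Dvoretzky–Kiefer–Wolfowitz inequality, with the stated probability $u_{t+1}^W\le g(u_t^W)+2n^{-2/5}$ for all $t$. Choose an integer $C_0$ with $\kappa_0C_0^2\ge C_0+2$. The claim is trivial for $t\le C_0$. If it holds at some $t\in[C_0,n^{1/5}]$, then (3) gives
$$u_{t+1}^W\le\frac{C_0}t-\frac{\kappa_0C_0^2-2}{t^2}\le\frac{C_0}{t+1}.\qquad∎$$

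A free node is a *wire at time $t$* if it has exactly one live slot for $y(t)$. A *wire* means a wire at time $\infty$. Let $d_v\in[K]$ be the out-degree of $v$ in $\Gamma$.

**Lemma 3.** *Condition on $\mathcal H$, with $u=s/n>0$. The $d_v$ are independent copies of a variable $d$ whose law depends only on $u$, and*
$$\theta:=\mathbb P(d\ge2)=bu+O(u^2),\qquad \mathbb P(d\ge3)=O(u^2).$$
*A free node fails to be a wire at time $t$ with probability $O(u_t)$. Given which slots are live at each time, the heads of the arcs of $\Gamma$ are independent and uniform on $S$.*

*Proof.* By Lemma 1(b), each gate is conditioned on an event of probability $g(u)=u+O(u^2)\ge\kappa_0u$. Before conditioning, it has at least two live slots for $y(\infty)$ with probability $bu^2+O(u^3)$, and at least three with probability $O(u^3)$. By the invariance of the law, the distribution of its number of live slots depends only on $u$.

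A free node that is not a wire at time $t$ has one input in $S$ and a second input starred in $y(t)$. Before conditioning, this has probability at most $K^2uu_t$.

Finally, all nodes of $S$ are starred at all times. Replacing an input in $S$ by another node of $S$ therefore changes no live slot, which gives the last claim. ∎

### 2.2 The limit law of the free set

Let $H(p)=\#\{v:V_v\le p\}$. The iteration in Lemma 1(a) is monotone and starts from $n$. We may therefore take
$$s=\max\{0\le j\le n:H(g(j/n))\ge j\}. \tag{4}$$

**Lemma 4.** $s/n^{2/3}\xrightarrow{d}\xi$, *and $0<\xi<\infty$ almost surely.*

*Proof.* The process $H(p)/(np)$ is a martingale as $p$ decreases. If $s\ge j_0$, then (3) and (4) show that it reaches $1+\kappa_0j_0/n$ at some $p\ge\kappa_0j_0/n$. By Doob's $L^2$ inequality,
$$\mathbb P(s\ge j_0)\le\frac{n^2}{\kappa_0^3j_0^3}. \tag{5}$$

The process $(H(p)-np)/(1-p)$ is a martingale as $p$ increases. For $p=O(n^{-1/3})$ its jumps are bounded and its predictable variation is asymptotic to $np$. Put $j=\lfloor xn^{2/3}\rfloor$. By (1) and the martingale central limit theorem,
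$$n^{-1/3}\big(H(g(j/n))-j\big)\Rightarrow B(x)-\kappa x^2$$
as processes on every bounded interval.

For $0<x<x'$, the maximum of the limit over $[x,x']$ has no atom, since it is $B(x)$ plus an independent variable. Let $n\to\infty$ and then $x'\to\infty$, using (5). This gives $\mathbb P(s\ge xn^{2/3})\to\mathbb P(\xi\ge x)$. The laws of the iterated logarithm at zero and at infinity give $0<\xi<\infty$. ∎

## 3 The size of the one-in-core

In this section all probabilities are conditional on $\mathcal H$, and $s\ge1$.

### 3.1 A product formula and a tail bound

Fix $R\subseteq S$ with $|R|=r\ge1$. Following [3], we have $\mathcal O=R$ if and only if

1. every arc leaving a node of $R$ ends in $R$, and every node of $R$ receives such an arc;
2. $\Gamma[S\setminus R]$ is acyclic.

The set $\mathcal O$ clearly has both properties. Conversely, under the first, walking backwards in $R$ leads to a cycle, so $R\subseteq\mathcal O$. Under both, $R$ is closed and contains every cycle, so $\mathcal O\subseteq R$.

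The two conditions involve disjoint sets of gates. Let $a(r)$ be the probability of the second, and let $J=\sum_{v\in R}(d_v-1)$. The first asks for a surjection from $r+J$ arcs onto $R$. Write $(s)_r=s(s-1)\cdots(s-r+1)$, and use braces for Stirling numbers of the second kind. Summing over $R$ gives
$$\mathbb P(|\mathcal O|=r)=\frac{(s)_r}{s^r}\ \mathbb E\left[\left\{{r+J\atop r}\right\}s^{-J}\right]a(r). \tag{6}$$

**Lemma 5.** *For a constant $C$ and all $1\le r\le s$,*
$$\mathbb P(|\mathcal O|=r)\le\frac{2r}s\exp\Big(-\frac{r^2}{4s}+C\theta r\Big).$$

*Proof.* If the second condition holds, the first arcs of the nodes outside $R$ form a forest rooted in $R$. There are $rs^{s-r-1}$ such forests, so $a(r)\le r/s$. Equality holds when $\theta=0$.

Since $r+J\le Kr$,
$$\left\{{r+J\atop r}\right\}s^{-J}\le\binom{r+J}J\Big(\frac rs\Big)^J\le\frac{(Kr^2/s)^J}{J!}\le(4K)^Je^{r^2/(4s)}. \tag{7}$$
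Moreover, $\mathbb E(4K)^J\le(1+(4K)^K\theta)^r$ and $(s)_r/s^r\le2e^{-r^2/(2s)}$. Substitute these bounds in (6). ∎

### 3.2 The local limit law of the one-in-core

We use the following case of a theorem of Caravenna and Chaumont [4]. Take an aperiodic integer random walk whose steps have mean zero and variance one. Start it at $r$, and condition it to stay positive before time $s$ and to equal zero at time $s$. If $r/\sqrt s\to x>0$, then the path, with time divided by $s$ and space by $\sqrt s$, converges weakly to $R_x$.

**Lemma 6.** *Suppose that $s\to\infty$, $\theta\sqrt s\to\beta<\infty$, $\mathbb P(d\ge3)=O(1/s)$ and $r/\sqrt s\to x>0$. Then*
$$\sqrt s\,\mathbb P(|\mathcal O|=r)\to\rho_\beta(x).$$
*If we also require every node of $\mathcal O$ to be a wire, the limit is the term $j=0$ of $\rho_\beta(x)$.*

*Proof.* We have $(s)_r/s^r\to e^{-x^2/2}$, and $J$ converges to a Poisson variable of mean $\beta x$. For fixed $j$, $\left\{{r+j\atop r}\right\}\sim(r^2/2)^j/j!$. The variable in the expectation in (6) is at most $e^{Kr^2/s}$, by (7). Hence that expectation tends to
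$$e^{-\beta x}\sum_{j\ge0}\frac{(\beta x^3/2)^j}{(j!)^2}. \tag{8}$$
Requiring all nodes of $R$ to be wires retains only $J=0$.

It remains to estimate $a(r)$. Start from $R$, and in each round add all nodes whose arcs all end in the current set. The complement of $R$ is acyclic exactly when this process exhausts $S$.

Let $G(z)=\mathbb Ez^d$. Let $(z_v)_{v\in S\setminus R}$ be independent with distribution function $G$, and put $Y(z)=\#\{v:z_v\le z\}$. By the argument of Lemma 1(a), the successive sizes have the law of $N_0=r$, $N_{t+1}=r+Y(N_t/s)$. Thus $a(r)$ is the probability of the event
$$\mathcal A=\{X_k>0\text{ for }0\le k<s\},\qquad X_k=r+Y(k/s)-k.$$

Let $\mathbb P_0$ be the law under which the $z_v$ are uniform. This is the case $\theta=0$, so $\mathbb P_0(\mathcal A)=r/s$. Changing measure gives
$$a(r)=\frac rs\,\mathbb E_0\Big[\prod_vG'(z_v)\,\Big|\,\mathcal A\Big]. \tag{9}$$
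Under $\mathbb P_0(\cdot\mid\mathcal A)$, the path $X$ is a walk with steps $\mathrm{Poisson}(1)-1$, conditioned to first hit zero at time $s$. Its rescaled path converges to $R_x$. In particular, the empirical law of the $z_v$ tends to the uniform law.

Write $G'(z)=1+\theta(2z-1)+Q_s(z)/s$. Here $Q_s$ is a polynomial of bounded degree and bounded coefficients, with $\int_0^1Q_s=0$. Then
$$\log\prod_vG'(z_v)=\theta\sum_v(2z_v-1)-\frac{\theta^2}2\sum_v(2z_v-1)^2+\frac1s\sum_vQ_s(z_v)+o(1).$$
The second and third terms are bounded, and they tend in probability to $-\beta^2/6$ and $0$. For the first term,
$$\sum_v(2z_v-1)=s-r-2\int_0^1Y(z)\,dz=r-\frac2s\sum_{k<s}X_k+O(1).$$
On $\mathcal A$ this is at most $r+O(1)$, so the product in (9) is bounded. Therefore
$$\frac sr\,a(r)\to e^{\beta x-\beta^2/6}\,\mathbb E\Big[e^{-2\beta\int_0^1R_x}\Big].$$
Combine this with (6) and (8). ∎

*Proof of Theorem 1.* If $s/n^{2/3}\to\zeta\in(0,\infty)$, Lemma 3 gives the hypotheses of Lemma 6 with $\beta=b\zeta^{3/2}$. Lemma 5 provides an integrable majorant. By dominated convergence, $\rho_\beta$ has integral one and is the limiting density of $|\mathcal O|/\sqrt s$. Now apply Lemma 4. ∎

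The same argument shows that
$$\mathbb P(\text{all nodes of }\mathcal O\text{ are wires})\to p_0:=\mathbb E\int_0^\infty xe^{-x^2/2-\beta^2/6-2\beta\int_0^1R_x}\,dx>0, \tag{10}$$
where $\beta=b\xi^{3/2}$, the bridges are independent of $\xi$, and the probability is now unconditional.

## 4 The number of attractors

### 4.1 Reduction to the one-in-core

**Lemma 7.** *Two periodic states that agree on $\mathcal O$ are equal. Hence $A_n$ and $L_n^*$ are at most $2^{|\mathcal O|}$.*

*Proof.* By (2), periodic states refine $y(\infty)$, so the two trajectories agree on the frozen nodes at all times. Since no arc leaves $\mathcal O$, they also agree on $\mathcal O$ at all times. Since $\Gamma[S\setminus\mathcal O]$ is acyclic, they agree everywhere after $n$ steps. Finally, the update map is injective on periodic states. ∎

### 4.2 Cycles of wires

A *register* is a cycle of $\Gamma$ that consists of wires. Number its nodes $v_1,\dots,v_\ell$ so that the arc of $v_i$ points to $v_{i-1}$, with indices modulo $\ell$. The states refining $y(\infty)$ form an invariant set, and on this set
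$$x_{v_i}(t+1)=x_{v_{i-1}}(t)\oplus\sigma_i \tag{11}$$
for some *signs* $\sigma_i\in\{0,1\}$.

The map (11) is a bijection of $\{0,1\}^\ell$ whose order divides $2\ell$. Different orbits of it lead to different attractors. So a register of length $\ell$ forces
$$A_n\ge2^\ell/(2\ell). \tag{12}$$

The map also has an orbit of length $\ell$ or $2\ell$. To see this, complement suitable coordinates so that $\sigma_2=\dots=\sigma_\ell=0$. If $\sigma_1=0$, start from a state with a single one. If $\sigma_1=1$, start from the zero state.

Write $C$ for a cyclic sequence of distinct free nodes, and $|C|$ for its length. Fix a time $t(\ell)\le\infty$ for each length $\ell$. Let $I_C$ indicate that $C$ is a register all of whose nodes are wires at time $t(|C|)$.

**Lemma 8.** *Condition on $\mathcal H$, and let $p_\ell$ be the probability that a free node is a wire at time $t(\ell)$. Then*
$$\lambda_\ell:=\sum_{|C|=\ell}\mathbb EI_C=\frac{(s)_\ell\,p_\ell^\ell}{\ell s^\ell},\qquad \mathbb EI_CI_{C'}\le\mathbb EI_C\,\mathbb EI_{C'}\quad(C\ne C').$$
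*Consequently, for weights $w_\ell\ge0$, the sum $\sum_Cw_{|C|}I_C$ has variance at most $\sum_\ell w_\ell^2\lambda_\ell$.*

*Proof.* There are $(s)_\ell/\ell$ cyclic sequences of length $\ell$. By Lemma 3, each occurs with probability $(p_\ell/s)^\ell$. Disjoint sequences occur independently. Distinct sequences that share a node cannot both occur, since a wire has only one arc. ∎

Until Section 5.2 we take $t(\ell)=\infty$, so that $p_\ell=1-\theta$.

### 4.3 The typical number and the mean

*Proof of Theorem 2(a).* The upper bound follows from Lemma 7 and Theorem 1.

By Lemma 4, there is $x>0$ such that, for large $n$, with probability at least $1-\delta/4$,
$$xn^{2/3}\le s\le n^{2/3}/x. \tag{13}$$
Under (13), $\theta\sqrt s$ is bounded. Thus $\lambda_\ell\ge c_x/\ell$ for all $\ell\le\sqrt s$, where $c_x>0$ depends only on $x$ and the law.

For fixed $h\in(0,1)$, the number of registers with length in $[h\sqrt s,\sqrt s]$ therefore has conditional mean at least $c_x\log(1/h)-o(1)$. By Lemma 8, its variance is at most its mean. If $h$ is small enough, Chebyshev's inequality shows that such a register exists with conditional probability at least $1-\delta/4$. Now apply (12). ∎

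*Proof of Theorem 2(b).* Clearly $A_n\le2^n$. Let $h>0$ be small. By (4), Cramér's theorem and $h-g(h)=O(h^2)$,
$$\mathbb P(s\ge hn)\ge\exp(-C_1h^3n+o(n)),$$
where $C_1$ does not depend on $h$. By (3), (4) and Chernoff's bound,
$$\mathbb P(s=j)\le\exp\big(-\kappa_0^2j^3/(2n^2)\big).$$
So for a large constant $C_2$, again independent of $h$,
$$\mathbb P(hn\le s\le C_2hn)\ge\exp(-C_1h^3n+o(n)).$$

On this event $\theta\le1/10$, provided that $h$ is small. For $\ell=\lfloor hn/10\rfloor$ we then have $\lambda_\ell\ge0.81^\ell/\ell$. There are at most $n/\ell$ registers of length $\ell$, so one exists with conditional probability at least $0.81^\ell/n$. By (12),
$$\mathbb EA_n\ge1.62^\ell\exp(-C_1h^3n+o(n)).$$
This is exponentially large when $h$ is small enough. ∎

## 5 The length of attractors

### 5.1 The longest attractor

Let $T$ be the least common multiple of the lengths of all registers. The next lemma adapts the estimate of Erdős and Turán [8] for permutations and of Harris [11] for mappings.

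**Lemma 9.** $\log T/\log^2n\to1/18$ *in probability.*

*Proof.* Condition on $\mathcal H$ satisfying (13). Then $\lambda_\ell\le\ell^{-1}e^{-\ell(\ell-1)/(2s)}$ for all $\ell$, and $\lambda_\ell\sim1/\ell$ uniformly for $\ell\le\sqrt s/\log s$. Hence $\Sigma=\sum_CI_C\log|C|$ has mean
$$(\tfrac18+o(1))\log^2s=(\tfrac1{18}+o(1))\log^2n.$$
By Lemma 8, its variance is $O(\log^3n)$.

Let $D_m$ count the registers whose length is divisible by $m$, and put $h=1+\log s$. Then $\mathbb ED_m\le h/m$ and $\mathbb ED_m(D_m-1)\le h^2/m^2$. Summing over prime powers $p^k$, we have
$$0\le\Sigma-\log T=\sum_{p^k}(D_{p^k}-1)_+\log p.$$
The right side has mean at most $\sum_m\min(h/m,h^2/m^2)\log m=O(h\log^2h)$, which is $o(\log^2n)$. The lemma follows from the inequalities of Chebyshev and Markov, since (13) has probability close to one for small $x$. ∎

*Proof of Theorem 3(b) and (c).* Choose a state refining $y(\infty)$ that puts every register on an orbit whose length is a multiple of the length of that register. Its attractor has length divisible by $T$, so $L_n^*\ge T$. Lemmas 7 and 9 and Theorem 1 now give (b).

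If all nodes of $\mathcal O$ are wires, then $\mathcal O$ is a union of registers. By Lemma 7, every attractor length then divides $2T$. Thus (10) and Lemma 9 give (c). ∎

### 5.2 The attractor reached from a given state

We now prove Theorem 3(a). We select registers that become autonomous early, show that their signs do not affect the signals that enter them, and then use the randomness of the signs.

Let $C_0$ be as in Lemma 2, and put
$$\alpha=\frac1{20+3K^2C_0},\qquad M=\lfloor n^\alpha\rfloor,$$
$$\Lambda=\{qm:\ q\text{ prime},\ M<q\le M^2,\ 1\le m\le M\}.$$
Each $\ell\in\Lambda$ determines its prime $q$, and $\ell\le M^3\le n^{3/20}$. A register is *early* if its length $\ell$ lies in $\Lambda$ and all its nodes are wires at time $\lfloor\ell/2\rfloor$.

**Lemma 10.** *For some $c_1'>0$, whp there are at least $c_1'\log n$ early registers, and their primes are distinct.*

*Proof.* Whp $s\ge\sqrt n$ and the conclusion of Lemma 2 holds for $W=\emptyset$. Condition on such an $\mathcal H$, and apply Lemma 8 with $t(\ell)=\lfloor\ell/2\rfloor$.

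Lemma 3 gives $p_\ell\ge1-O(1/\ell)$. So $\lambda_\ell$ lies between a positive constant multiple of $1/\ell$ and $1/\ell$, uniformly on $\Lambda$. By Mertens' theorem, $\sum_{\ell\in\Lambda}1/\ell\sim(\log2)\log M$. Chebyshev's inequality gives the first claim.

The expected number of pairs of early registers with the same prime is at most $\sum_{q>M}(1+\log M)^2/q^2=o(1)$. ∎

Let $\Delta$ be the set of nodes on early registers. For $v\in\Delta$, call its unique live slot for $y(\infty)$ the *main slot*, and call the others *side slots*.

A *feedback path* is a sequence $w_0,\dots,w_j$, with $1\le j\le M^3$, that satisfies the following conditions.

- The nodes $w_0$ and $w_j$ lie in $\Delta$, and may coincide. The other nodes are distinct and lie outside $\Delta$.
- For $1\le i<j$, the node $w_{i-1}$ is the input of a slot of $w_i$ that is live for $y(i-1)$.
- The node $w_{j-1}$ is the input of a side slot of $w_j$.

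**Lemma 11.** *Whp there is no feedback path.*

*Proof.* Fix a candidate path, together with candidate registers through $w_0$ and $w_j$. These two registers are equal or disjoint. Let $W$ be the set of all nodes involved, so that $|W|\le3M^3$.

A slot that is live for $y(t)$ is live for $y^W(t)$. Condition on the process $y^W$, which is independent of the gates of $W$. Fix $v,w\in W$ and a slot of $v$. Its input is $w$ with probability $1/n$. Some other input of $v$ is starred in $y^W(t)$ with probability at most $Ku_t^W$. If none is, the slot is live with probability $c_1$, and $c_1=g'(0)/K=1/K$. Summing over the slots gives
$$\mathbb P\big(w\text{ is the input of a slot of }v\text{ live for }y^W(t)\ \big|\ y^W\big)\le\frac{1+K^2u_t^W}n .$$

Use this with $t=i-1$ for each interior node $w_i$, and with $t=\infty$ for each register node other than $w_j$. The node $w_j$ has prescribed inputs in two different slots, which has probability at most $K^2/n^2$. The candidate thus occurs with probability at most
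$$K^2n^{-|W|-1}\,\mathbb E\Big[(1+K^2u_\infty^W)^{2M^3}\prod_{0\le t<M^3}(1+K^2u_t^W)\Big].$$

On the event of Lemma 2, the first factor in the expectation is $O(1)$ and the product is $O(M^{3K^2C_0})$. The complementary event contributes at most $2(1+K^2)^{3M^3}e^{-2n^{1/5}}=o(1)$.

There are $O(M^9)$ choices of shape. A shape consists of $j$ and either two register lengths, or one length and the relative position of $w_0$ and $w_j$. Each shape has at most $n^{|W|}$ labelings. The expected number of feedback paths is therefore $O(M^{9+3K^2C_0}/n)=o(1)$. ∎

For $v\in\Delta$, let $\varphi_v$ be the operation that negates the variable in the main slot of $f_v$. The input of that slot is starred at all times. So $\varphi_v$ changes neither $\mathcal H$ nor any live slot. It therefore preserves the early registers and the feedback paths. It flips the sign of $v$ and, by the invariance of the law, preserves the probability of the network.

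These commuting involutions partition the networks into classes. Conditional on a class, the signs of the nodes of $\Delta$ are independent and uniform.

**Lemma 12.** *Fix the initial state and a class with no feedback path. For $t<M^3$, the values at time $t$ of the inputs in the side slots of $\Delta$ do not depend on the signs.*

*Proof.* Let $Z_0=\Delta$. Let $Z_{t+1}$ consist of $\Delta$ and all nodes having a slot that is live for $y(t)$ and has its input in $Z_t$. By (2), $x_w(t+1)$ is determined by the gate of $w$ and the inputs in its slots live for $y(t)$. By induction, $x_w(t)$ does not depend on the signs when $w\notin Z_t$.

Suppose that a side input $w$ lies in $Z_t$ for some $t<M^3$. Trace it back to $\Delta$, at each step using the first time at which the current node belongs to one of the sets $Z_k$. These times strictly decrease. We obtain distinct nodes $w_0,\dots,w_i=w$, with $i\le t$, of which only $w_0$ is in $\Delta$.

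For $k\ge1$, the first time of $w_k$ is at least $k$. Live slots only disappear, so the slot of $w_k$ containing $w_{k-1}$ is live for $y(k-1)$. Appending the node whose side slot contains $w$ gives a feedback path, a contradiction. ∎

*Proof of Theorem 3(a).* Fix the initial state $x$, and condition on a class for which Lemmas 10 and 11 hold. Take an early register $v_1,\dots,v_\ell$ with $\ell=qm$, and put $\tau=\lfloor\ell/2\rfloor$.

By Lemma 12, up to time $\tau$ each value $x_{v_i}(t+1)$ is a fixed function of $x_{v_{i-1}}(t)\oplus\sigma_i$. The function may depend on $i$ and $t$, but not on the signs. Hence $x_{v_i}(\tau)$ depends only on the signs $\sigma_{i-\tau+1},\dots,\sigma_i$.

From time $\tau$ on, the register obeys (11), by (2). Its state is therefore periodic from time $\tau$, with a least period $P$ that divides both $2\ell$ and $L_n(x)$.

Suppose that $q\nmid P$. Then $P$ divides $2m$. As $q$ is odd, $P$ also divides $k=m(q-1)$, and $\tau<k<\ell$. Thus $x_{v_k}(\tau+k)=x_{v_k}(\tau)$. By (11), this says that
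$$x_{v_k}(\tau)\oplus x_{v_\ell}(\tau)\oplus\sigma_1\oplus\dots\oplus\sigma_k=0. \tag{14}$$

Neither $x_{v_k}(\tau)$ nor $x_{v_\ell}(\tau)$ depends on $\sigma_1$. So (14) fails with probability exactly $1/2$, and when it fails, $q$ divides $L_n(x)$. Equation (14) involves only the signs of this register, so these events are independent for different early registers.

Whp, therefore, at least $\frac13c_1'\log n$ distinct primes larger than $M$ divide $L_n(x)$. This gives $\log L_n(x)\ge\frac13c_1'\alpha\log^2n$. None of the error bounds depends on $x$. ∎

## 6 Extensions

The inputs of a node are often required to be distinct from each other and from the node. This event has probability tending to $e^{-K(K+1)/2}$ [3]. Conditioning on it preserves statements that hold whp and bounds in probability. So Theorem 2(a) and Theorem 3(a) and (b) also hold in that model.

Our bounds place the logarithm of the median attractor length between the orders $\log^2n$ and $n^{1/3}$. To locate it, one must understand the parts of $\mathcal O$ that contain gates with two live slots. One such part obeys $x(t)=x(t-i)\oplus x(t-j)$, whose longest period is the order of a trinomial over $\mathbb F_2$. Thus the question has an arithmetic component. We also leave open whether the constant in Theorem 3(a) can be taken arbitrarily close to $1/18$.

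The second condition in (1) ensures that freezing from the all-star state reaches almost every node. It fails for the biased five-input model described in the appendix, although $g'(0)=1$ there. That case needs a different description of the frozen nodes.

## Appendix

### 1. Examples of critical laws

**Lemma A1.** *The following laws are critical.*

(a) *Any invariant law with $K=2$ under which the constant functions have total probability $a>0$, and the two parity functions also have total probability $a$. Here $\kappa=a$.*

(b) *For $K\in\{2,3,4\}$, the law with independent truth-table entries, each equal to one with probability $p$, where $2Kp(1-p)=1$. Here $\kappa=(K-1)/(4K)$.*

*Proof.* (a) A parity function is non-constant on every edge of the square. Every other non-constant function is non-constant on half of the edges. Thus $c_1=a+(1-2a)/2=1/2$ and $c_2=1-a$, which gives $g(u)=u-au^2$.

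(b) Here $c_j=1-p^{2^j}-(1-p)^{2^j}$. Hence $c_1=1/K$, $c_2=2/K-1/(2K^2)$ and $c_K<1$. For $K=4$ we also have $c_3=1471/2048<3/4$. In the identity
$$u-g(u)=\sum_{j=2}^K\binom Kju^j(1-u)^{K-j}\Big(\frac jK-c_j\Big),$$
every coefficient is therefore positive. The coefficient of $u^2$ on the right is $\binom K2/(2K^2)=(K-1)/(4K)$. ∎

For $K=5$ and $10p(1-p)=1$, the same identity gives $g(1/2)>1/2$, so (1) fails.

### 2. An inequality for empirical distributions

Lemma 2 uses the Dvoretzky–Kiefer–Wolfowitz inequality in Massart's form [21]. For $m$ independent uniform variables $V_1,\dots,V_m$ on $[0,1]$ and every $h>0$,
$$\mathbb P\Big(\sup_{0\le p\le1}\big|\#\{i:V_i\le p\}-mp\big|>h\Big)\le2e^{-2h^2/m}.$$
We apply it with $m=n-|W|$ and $h=n^{3/5}$.
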